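\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\one}{\mathbf{1}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\sem}{\mathrm{ss}}

\begin{document}

\title{Three-Sheeted Chiral $n$-Point Functions and the Reconstruction of
Vertex Operator Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a unitary vertex operator algebra without non-abelian currents
is determined by its partition functions on triple covers of the sphere, and
that double covers do not suffice. We also identify the vertex algebra
generated by pairs of branch points when there are no currents.
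\end{abstract}

\section{Introduction}

Mason and Tuite \cite{MT} computed the genus one $n$-point functions of free
boson and lattice vertex operator algebras (VOAs) as input for the
construction, by sewing, of chiral amplitudes at every genus. For a
holomorphic VOA $V$ the resulting partition function $Z_V^{(g)}$ is now known
to be a modular form on the moduli space of genus $g$ curves \cite{C2},
\cite{CC}. The proposal that these functions determine the theory goes back to
Friedan and Shenker \cite{FS}. It was examined by Gaberdiel and Volpato
\cite{GV}, and it is the Reconstruction Conjecture of Carpi and Codogni
\cite{CC}.

The purpose of this paper is to show that much less information is enough. We
attach to $V$ a family of rational functions, its \emph{three-sheeted
$n$-point functions}. They are the sewing coefficients of the partition
function on triple covers of the sphere. In physical terms they are the
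correlators of transposition twist fields in three replicas of $V$. Theorem
\ref{Main} states that, for every unitary VOA, they determine the commutant of
the semisimple Lie algebra $[V_1,V_1]$. In particular they determine $V$ itself
if $V_1$ is abelian or zero. No rationality assumption is made. For holomorphic
$V$ this means that $Z_V^{(g)}$ need only be known on the trigonal locus, which
has dimension $2g+1$ rather than $3g-3$. The number three is best possible. If
$V_1=0$ we also obtain a Schur--Weyl duality: pairs of branch points generate
all $\mathrm{Aut}(V)$-invariant states in $V\otimes V\otimes V$.

The closest earlier results concern lattices. Codogni and Shepherd-Barron
\cite{CS} showed that no non-zero stable Siegel modular form vanishes on all
Jacobians, and Shepherd-Barron \cite{SB} extended this to trigonal Jacobians.
Poor \cite{P} and Codogni \cite{C1} showed that it fails for hyperelliptic
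Jacobians. We take from \cite{CS}, \cite{SB} the idea that opening a node
produces a derivative transverse to the family of curves under study. The
expansion of a pair of twist fields in local operators is familiar in physics,
e.g.\ \cite{CCT}. Our use of invariant theory to recover a tensor from its graph
contractions follows \cite{Sz}, \cite{Sch}.

We do not settle the case of non-abelian $V_1$. Whether three sheets also
determine $[V_1,V_1]$, and the way it is glued to its commutant, is left open.
Reconstruction from the full collection of partition functions, for every
unitary VOA, is a by-product of our proofs (Remark \ref{RemFull}).

The paper is organized as follows. Section 2 fixes the facts about VOAs that we
need. The main results are in Section 3, which is purely algebraic. There we
first show that access to the stress tensor of each separate sheet gives all
graph contractions of the structure constants. We then obtain this access, in
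turn, when there are no currents, when the currents are free bosons, and for
the commutant in general. Section 4 interprets the results on trigonal curves
and shows that they fail for hyperelliptic curves.

We write $x_{ij}=x_i-x_j$. The three factors of $V^{\otimes 3}$ are called
\emph{sheets}. For $v\in V$ we write $v_i\in V^{\otimes 3}$ for $v$ on sheet $i$
with the vacuum on the other sheets, and $L_i(n)$ for $L(n)$ acting on sheet
$i$. For a symmetric tensor $w\in V\otimes V$, we write $w^{ij}$ for $w$ placed
on sheets $i\neq j$. A curve is \emph{trigonal} if it has a map of degree three
to the sphere.

\section{Vertex Operator Algebras}

We refer to \cite{FHL} for general background and write
$Y(v,z)=\sum v(n)z^{-n-1}$. All VOAs below have the form
$V=\C\one\oplus V_1\oplus V_2\oplus\cdots$ with $\dim V_h<\infty$, and carry a
non-degenerate invariant bilinear form $(\,,)$ with $(\one,\one)=1$. The form is
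symmetric and $L(1)V_1=0$ \cite{L}. The adjoint of $L(n)$ is $L(-n)$, and the
adjoint of $J(n)$ is $-J(-n)$ for $J\in V_1$. We set
$\langle v\rangle=(\one,v)$, and we omit the final $\one$ in correlation
functions.

$V$ is \emph{unitary} if it has an antilinear involutive automorphism whose
fixed space $V^{\R}$ is positive-definite for $(\,,)$ \cite{DL}, \cite{CKLW}.
Examples are the Heisenberg VOAs, the VOAs of positive-definite even lattices,
and the Moonshine module $V^\natural$.

For $h\geq 1$ let $Q_h=V_h\cap\ker L(1)$ be the space of quasi-primary states.
Then $V$ is the orthogonal sum of $\C\one$ and the spaces $L(-1)^kQ_h$, $k\geq0$.
For quasi-primary states $u,v,w$ of weights $h_1,h_2,h_3$ we have
\begin{align}
\langle Y(u,x_1)Y(v,x_2)\rangle&=\frac{(-1)^{h_1}(u,v)}{x_{12}^{2h_1}},
\label{twopt}\\
\langle Y(u,x_1)Y(v,x_2)Y(w,x_3)\rangle&=
\frac{C(u,v,w)}{x_{12}^{h_1+h_2-h_3}x_{23}^{h_2+h_3-h_1}x_{13}^{h_1+h_3-h_2}},
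\label{threept}
\end{align}
which defines the trilinear form $C$ of structure constants.

Let $\Omega_h=\sum\phi\otimes\phi^*$, where $\phi,\phi^*$ run over dual bases of
$V_h$. Let $\hat\Omega_h$ be the corresponding sum for $Q_h$. For $h\geq1$,
\begin{equation}
\Omega_h=\sum_{k=0}^{h-1}\frac{(2h-2k-1)!}{k!\,(2h-k-1)!}\,
\big(L(-1)^k\otimes L(-1)^k\big)\hat\Omega_{h-k}.
\label{Casimirs}
\end{equation}
The genus $g$ partition function is the formal series
\begin{equation}
Z_V^{(g)}=\sum_{h_1,\ldots,h_g\geq0}\rho_1^{h_1}\cdots\rho_g^{h_g}
\sum_{\phi_1,\ldots,\phi_g}
\Big\langle\prod_{k=1}^gY(\phi_k,x_k)Y(\phi_k^*,y_k)\Big\rangle ,
\label{Zg}
\end{equation}
where $\phi_k$ runs over a basis of $V_{h_k}$. Its coefficients are rational
functions.

We repeatedly use the following way of contracting a group of fields.

\begin{lemma}\label{LemCollide}
Let $u_1,\ldots,u_m$ be homogeneous of total weight $h$. In any matrix element
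whose other vertex operators are at points different from $p\neq0$,
\[
\lim_{s\to0}s^hY(u_1,p+sx_1)\cdots Y(u_m,p+sx_m)
=\langle Y(u_1,x_1)\cdots Y(u_m,x_m)\rangle\,\mathrm{Id}.
\]
\end{lemma}

\textbf{Proof.} By associativity, for small $s$ the product is the vertex
operator at $p$ of $Y(u_1,sx_1)\cdots Y(u_m,sx_m)\one$. The weight $k$ component
of this state is proportional to $s^{k-h}$. Only $k=0$ survives in the limit.
$\qed$

\medskip
Next we consider the Lie algebra $V_1$ of currents. Choose a basis $J^a$ with
$J^a(1)J^b=\delta_{ab}\one$, so that $\Omega_1=-\sum_aJ^a\otimes J^a$.

If $V$ is unitary then $V_1$ is the complexification of a compact Lie algebra.
Thus $V_1=\mathfrak g_0\oplus\mathfrak g_1\oplus\cdots\oplus\mathfrak g_m$, with
$\mathfrak g_0$ the center and the other summands simple. We take the $J^a$
adapted to this orthogonal decomposition. The Killing form of $\mathfrak g_s$ is
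$2r_s$ times the form $J(1)J'$, where $r_0=0$ and $r_s>0$ for $s\geq1$. The
Sugawara vectors
\begin{equation}
\omega^s=\frac1{2(1+r_s)}\sum_{J^a\in\mathfrak g_s}J^a(-1)J^a(-1)\one
\label{Sugawara}
\end{equation}
are mutually commuting Virasoro vectors in $V^\R$.

Set $\omega^\sem=\sum_{s\geq1}\omega^s$, with modes $L^\sem(n)$. The operator
$L^\sem(0)$ is self-adjoint and non-negative. Its kernel is the commutant of
$[V_1,V_1]$, which we denote by $V^\ab$. This is a unitary VOA with conformal
vector $\omega-\omega^\sem$ and with abelian weight one space $\mathfrak g_0$
(cf.\ \cite{FZ}, \cite{CKLW}). If $V_1$ is abelian then $V^\ab=V$.

\section{Three-Sheeted $n$-Point Functions}

Define rational numbers $a_1=1,a_2,\ldots$ by
\[
e^Dz=z+\frac\epsilon z,\qquad D=\sum_{n\geq1}a_n\epsilon^nz^{1-2n}\frac d{dz},
\]
and put $U_\epsilon=\exp\big(\sum_{n\geq1}a_n\epsilon^nL(-2n)\big)$. We define
symmetric tensors $\Xi_h\in V\otimes V$, of weight $2h$, by
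\begin{equation}
\sum_{h\geq0}\epsilon^h\Xi_h=(U_\epsilon\otimes U_\epsilon)\,\Omega(\epsilon),
\qquad\Omega(\epsilon)=\sum_{h\geq0}\epsilon^h\Omega_h .
\label{Xi}
\end{equation}
As we explain in Section 4, this is the state created by two branch points
joining two sheets. The \emph{three-sheeted $n$-point functions} of $V$ are the
rational functions
\begin{equation}
\big\langle Y(\Xi^{i_1j_1}_{h_1},x_1)\cdots Y(\Xi^{i_nj_n}_{h_n},x_n)\big\rangle,
\label{npoint}
\end{equation}
computed in $V^{\otimes3}$. Those involving only sheets $1$ and $2$ are called
\emph{two-sheeted}.

\begin{lemma}\label{LemXi}
We have $\Xi_0=\one\otimes\one$ and
\begin{equation}
\Xi_1^{ij}=\omega_i+\omega_j-\sum_aJ^a_i(-1)J^a_j(-1)\one .
\label{Xi1}
\end{equation}
For $J\in V_1$ and $n\geq0$, the operator $J(n)\otimes1+1\otimes J(n)$
annihilates every $\Xi_h$.
\end{lemma}

\textbf{Proof.} The first statements are read off from (\ref{Xi}). For
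$f=\sum f_nz^n$ write $J[f]=\sum f_nJ(n)$. Since
$[L(m),J[f]]=-J[z^{m+1}f']$, we have
\[
U_\epsilon^{-1}J[f]U_\epsilon=J[e^Df]=J[f(z+\epsilon/z)].
\]
The formula for the adjoint of $J(m)$ gives
\[
(J[F(z)]\otimes1)\,\Omega(\epsilon)=-(1\otimes J[F(\epsilon/z)])\,\Omega(\epsilon)
\]
for any Laurent polynomial $F$. Take $F=(z+\epsilon/z)^n$, which is invariant
under $z\mapsto\epsilon/z$. $\qed$

\medskip
From (\ref{Xi1}) we find
\begin{equation}
\begin{split}
\langle Y(\Xi_1^{12},x_1)Y(\Xi_1^{13},x_2)\rangle&=\frac c{2x_{12}^4},\\
\langle Y(\Xi_1^{12},x_1)Y(\Xi_1^{12},x_2)\rangle&=\frac{c+\dim V_1}{x_{12}^4}.
\end{split}
\label{candl}
\end{equation}
So the functions (\ref{npoint}) determine the central charge $c$ and $\dim V_1$.

To compare several VOAs $V^{(1)},\ldots,V^{(r)}$ we work in the vertex algebra
\[
\mathcal A=(V^{(1)})^{\otimes3}\oplus\cdots\oplus(V^{(r)})^{\otimes3},
\qquad\mathcal A_0=\C^r .
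\]
A symbol such as $\Xi_h^{ij}$ or $\omega_i$ now denotes the corresponding
$r$-tuple. Let $\W\subseteq\mathcal A$ be the vertex subalgebra generated by all
the $\Xi_h^{ij}$. Let $\W^+$ be the subalgebra generated by $\W$ and
$\omega_1,\omega_2,\omega_3$. Both are graded, with finite-dimensional
homogeneous subspaces.

The space $\W_0$ is a unital subalgebra of $\C^r$, spanned by the values of the
tuples of functions (\ref{npoint}). For $r=2$, therefore, the two VOAs have the
same three-sheeted $n$-point functions if and only if $\W_0=\C(1,1)$.

A \emph{diagram} $\Gamma$ is a finite graph with edges labelled by positive
integers. Each vertex is either trivalent, with ordered half-edges, or
univalent. The univalent vertices carry distinct labels from $\{1,2,3\}$. We
allow loops without vertices, and we call $\Gamma$ \emph{closed} if it has no
univalent vertex.

Define $T_\Gamma\in\mathcal A$ by placing $\hat\Omega_h$ on each edge labelled
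$h$ and contracting with $C$ at each trivalent vertex. The end at the univalent
vertex $i$ is placed on sheet $i$, and unused sheets carry the vacuum. A loop
without vertices contributes $\dim Q_h$.

\begin{proposition}\label{PropDiagrams}
$\W^+$ contains $T_\Gamma$ for every diagram $\Gamma$. Moreover $\W^+_0$ contains
the values of all coefficients of $Z^{(g)}$, for every $g$.
\end{proposition}

\textbf{Proof.} $\W^+$ is stable under each $L_i(n)$. By (\ref{Xi}),
$\Xi_h^{ij}-\Omega_h^{ij}$ is obtained by applying such operators to the
$\Omega^{ij}_k$ with $k<h$. Hence $\Omega_h^{ij}\in\W^+$ by induction, and then
$\hat\Omega_h^{ij}\in\W^+$ by (\ref{Casimirs}).

Being stable under $L_1(0),L_2(0),L_3(0)$, the algebra $\W^+$ is graded by the
weights on the three sheets. Let $w\in\W^+$ be homogeneous for this grading.
Then
\[
\hat\Omega_h^{ij}(n)w=\sum_{p+q=n-1}\ \sum_\phi\phi_i(p)\phi^*_j(q)w,
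\]
where $\phi$ runs over a basis of $Q_h$. Different pairs $(p,q)$ give different
degrees, so each inner sum lies in $\W^+$.

Now fix $(i_k,j_k,h_k)$ for $1\leq k\leq n$, with $i_k\neq j_k$, and consider
\begin{equation}
\sum_{\phi_1,\ldots,\phi_n}\ \prod_{k=1}^n
Y\big((\phi_k)_{i_k},x_k\big)\,Y\big((\phi_k^*)_{j_k},y_k\big)\,\one ,
\label{wires}
\end{equation}
where $\phi_k$ runs over a basis of $Q_{h_k}$. By the preceding paragraph, every
coefficient of this formal series lies in $\W^+$. Each homogeneous component of
(\ref{wires}) is the expansion of a rational function with values in a
finite-dimensional space. Its values, and all their limits and derivatives,
therefore lie in $\W^+$.

Regard the $k$th factor as a wire with one end on sheet $i_k$ and the other on
sheet $j_k$. The positions of all the ends are independent. By Lemma
\ref{LemCollide} and (\ref{twopt}), (\ref{threept}), bringing two ends together
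on a sheet contracts them with $(\,,)$, and bringing three ends together
contracts them with $C$. In each case there is a non-zero scalar factor that
does not depend on the VOA.

In particular, take two wires from sheet $1$ to sheet $2$ and join their ends
on sheet $2$. The result is a wire with both ends on sheet $1$. Using $g$ such
wires, and applying derivatives as in (\ref{Casimirs}), we obtain the
coefficients of (\ref{Zg}).

Given $\Gamma$, use one wire for each edge. Form the trivalent vertices at
distinct non-zero points of sheet $1$, and close up each loop without vertices
in the same way. Place the end at the univalent vertex $i$ at the origin of
sheet $i$. The result is a non-zero multiple of $T_\Gamma$. $\qed$

\medskip
It remains to compare $\W^+$ with $\W$. If there are no currents, (\ref{Xi1})
gives
\begin{equation}
2\omega_1=\Xi_1^{12}+\Xi_1^{13}-\Xi_1^{23},
\label{threesheets}
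\end{equation}
and similarly for $\omega_2,\omega_3$. Thus $\W^+=\W$ in that case. This is the
point at which the third sheet is needed.

In the presence of currents $\W^+\neq\W$, because $\W$ commutes with the diagonal
currents by Lemma \ref{LemXi}. For free bosons the discrepancy is invisible in
weight zero.

\begin{proposition}\label{PropAbelian}
Suppose that the Lie algebras $V^{(1)}_1,\ldots,V^{(r)}_1$ are abelian and have
the same dimension $l$. Then $\W^+_0=\W_0$.
\end{proposition}

We begin the proof with a calculation in the Heisenberg VOA $H$ of rank $3l$,
generated by the $J_i^a$. For $u\in\C^3$ put $J_u^a=\sum_iu_iJ_i^a$. For a
symmetric $3\times3$ matrix $A$ put
\[
q(A)=\frac12\sum_{i,j,a}A_{ij}J_i^a(-1)J_j^a(-1)\one .
\]
Then
\begin{equation}
\begin{split}
[q(A)(0),J_u^a(-m)]&=mJ^a_{Au}(-m-1),\\
[q(A)(1),J_u^a(-m)]&=mJ^a_{Au}(-m).
\end{split}
\label{qaction}
\end{equation}
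We have $H=H'\otimes H''$, where $H'$ is generated by the diagonal currents
$K^a=J_1^a+J_2^a+J_3^a$, and $H''$ by the $J_u^a$ with $u_1+u_2+u_3=0$. The group
$O(l)$ acts on the index $a$ and preserves both factors.

\begin{lemma}\label{LemBoson}
The vectors $q(A)$, where $A$ is symmetric with zero row sums, generate
$(H'')^{O(l)}$.
\end{lemma}

\textbf{Proof.} Let $S$ be the subalgebra that they generate. Choose an
orthonormal basis $u,v$ of the plane $u_1+u_2+u_3=0$, and write
\[
B_{uv}(m,n)=\sum_aJ_u^a(-m)J^a_v(-n)\one,\qquad m,n\geq1,
\]
with $B_{uu}$, $B_{vv}$ defined in the same way. We have
$B_{uv}(1,1)=q(uv^t+vu^t)\in S$. Applying powers of $q(uu^t)(0)$ and
$q(vv^t)(0)$, and using (\ref{qaction}), we find that every $B_{uv}(m,n)$ lies in
$S$. Next,
\[
q(uv^t+vu^t)(1)B_{uv}(m,n)=mB_{vv}(m,n)+nB_{uu}(m,n).
\]
The two summands are eigenvectors of $q(uu^t)(1)$ with eigenvalues $0$ and $m+n$.
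So both lie in $S$.

Identify $H''$ with the polynomial ring in the creation operators. By the first
fundamental theorem for $O(l)$ \cite{We}, its invariants are polynomials in the
quadratic elements $B$ just considered. Let $b$ be an invariant of degree $d$.
Then $B(-1)b$ is the product $Bb$ plus an invariant of degree at most $d$. The
lemma follows by induction on $d$. $\qed$

\medskip
\textbf{Proof of Proposition \ref{PropAbelian}.} The chosen bases $J^a$ embed $H$
in each summand of $\mathcal A$, and we identify $H$ with its diagonal image.
Write $\omega_i=\nu_i+q(E_{ii})$, where $E_{ii}$ is a matrix unit. The $\nu_i$ are
Virasoro vectors commuting with $H$ and with each other. Let
$N_{ij}=(e_i-e_j)(e_i-e_j)^t$, so that $N_{ij}^2=2N_{ij}$. Then (\ref{Xi1}) and
(\ref{qaction}) give
\begin{align*}
\Xi_1^{ij}&=\nu_i+\nu_j+q(N_{ij}),\\
\Xi_1^{ij}(1)\Xi_1^{ij}&=2(\nu_i+\nu_j)+4q(N_{ij}).
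\end{align*}
Hence $\W$ contains each $\nu_i+\nu_j$, and so each $\nu_i$. It also contains each
$q(N_{ij})$. The $N_{ij}$ span the symmetric matrices with zero row sums, so
$(H'')^{O(l)}\subseteq\W$ by Lemma \ref{LemBoson}.

It follows that $\W^+$ is generated by the $\Xi_h^{ij}$ and the $q(E_{ii})$. The
space $\W_0^+$ is spanned by the values of the correlation functions of these
generators. By locality we may compute each such function with the fields
$q(E_{ii})$ on the right. So $\W_0^+$ is spanned by weight zero vectors $Pb$,
where $P$ is a product of modes of the $\Xi_h^{ij}$ and $b\in H^{O(l)}$ is
homogeneous.

Write $b=b_0+\sum_{a,\,n\geq1}K^a(-n)b_{a,n}$, where $b_0\in(H'')^{O(l)}$ is the
component of $b$ in $\one\otimes H''$. By Lemma \ref{LemXi}, $P$ commutes with
$K^a(-n)$. The vector $Pb_{a,n}$ has weight $-n$ and so vanishes. Therefore
$Pb=Pb_0\in\W_0$. $\qed$

\medskip
Unitarity has played no part so far. Combining (\ref{candl}) with Propositions
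\ref{PropDiagrams} and \ref{PropAbelian} for $r=2$, we obtain

\begin{corollary}\label{CorAllGenera}
Let $V,V'$ be VOAs with abelian weight one spaces and the same three-sheeted
$n$-point functions. Then every closed diagram has the same value for $V$ and
$V'$, and $Z_V^{(g)}=Z_{V'}^{(g)}$ for all $g$. $\qed$
\end{corollary}

We now remove the non-abelian currents.

\begin{lemma}\label{LemCommutant}
If unitary VOAs $V,V'$ have the same three-sheeted $n$-point functions, then so
do $V^\ab$ and $(V')^\ab$.
\end{lemma}

\textbf{Proof.} Consider first $V$ and a pair of sheets $i,j$. The currents
$J_i+J_j$ with $J\in\mathfrak g_s$ have Sugawara vector
\[
\delta^s=\frac1{2(2+r_s)}\sum_{J^a\in\mathfrak g_s}(J_i^a+J^a_j)(-1)^2\one .
\]
The coset Virasoro vector $t^s=\omega_i^s+\omega_j^s-\delta^s$ commutes with them
\cite{GKO}. Put $\nu=\omega-\sum_{s\geq0}\omega^s$. By (\ref{Sugawara}),
equation (\ref{Xi1}) becomes
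\[
\Xi_1^{ij}=(\nu_i+\nu_j)+2t^0+\sum_{s\geq1}(2+r_s)t^s .
\]
The vectors $\nu_i+\nu_j,t^0,t^1,\ldots$ are mutually commuting Virasoro vectors.
They are therefore orthogonal idempotents for the product $\frac12x(1)y$.

Choose a polynomial that vanishes at $0,1,2$ and equals $1$ at every number
$2+r_s$, $s\geq1$, occurring for $V$ or $V'$. Evaluating it on $\Xi_1^{ij}$ gives
$t=\sum_{s\geq1}t^s$ in both summands of $\mathcal A$. Thus $t\in\W$.

By unitarity $t(1)$ is diagonalizable. On each homogeneous subspace of
$\mathcal A$, the projection $\pi$ onto its kernel is a polynomial in $t(1)$.
Hence $\pi\Xi_h^{ij}\in\W$.

By Lemma \ref{LemXi}, $\Xi_h^{ij}$ lies in the commutant of the currents
$J_i+J_j$. This commutant is stable under $t(1)$, and on it
$t(1)=L^\sem_i(0)+L^\sem_j(0)$. Since $L^\sem(0)$ is non-negative,
$\pi\Xi^{ij}_h=((p\otimes p)\Xi_h)^{ij}$, where $p$ is the orthogonal projection
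of $V$ onto $V^\ab$.

Now $(p\otimes p)\Omega_h$ is the tensor $\Omega_h$ of $V^\ab$. Also $p$ commutes
with the modes of $\omega-\omega^\sem$, and $pL^\sem(-2n)=0$ for $n\geq1$. By
(\ref{Xi}), $(p\otimes p)\Xi_h$ is thus the tensor $\Xi_h$ of $V^\ab$. The same
holds for $V'$. The pairs of generators for $V^\ab$ and $(V')^\ab$ therefore lie in
$\W$, and $\W_0=\C(1,1)$ by hypothesis. $\qed$

\medskip
The last ingredient is classical invariant theory. For unitary $V$ the form $C$
is real on the Euclidean spaces $Q_h^\R=Q_h\cap V^\R$. Consider the compact
groups
\[
G=\prod_{h\geq1}O(Q_h^\R),\qquad G_N=\prod_{1\leq h\leq N}O(Q_h^\R),
\]
and let $C_N$ be the restriction of $C$ to weights at most $N$. We apply the
first fundamental theorem \cite{We} to each factor of $G_N$. It shows that the
invariant polynomials on the space of such trilinear forms are spanned by the
closed diagrams. It also shows that the equivariant polynomial maps from this
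space to $Q_{h_1}\otimes Q_{h_2}\otimes Q_{h_3}$ are spanned by diagrams with
univalent vertices. Here we allow $Q_0=\C\one$.

\begin{proposition}\label{PropInvariant}
Two unitary VOAs $V,V'$ for which every closed diagram has the same value are
isomorphic.
\end{proposition}

\textbf{Proof.} Loops without vertices give $\dim Q_h=\dim Q'_h$. So we may
identify the Euclidean spaces $Q_h^\R$ and $(Q_h')^\R$. Invariant polynomials
separate the orbits of a compact group on a real vector space. Hence, for each
$N$, the set of elements of $G$ carrying $C_N$ to $C_N'$ is non-empty. These sets
are closed and decrease with $N$. By compactness some $f\in G$ carries $C$ to
$C'$.

Extend $f$ to a map $V\to V'$ that sends $\one$ to $\one$ and commutes with
$L(-1)$. Then $f$ is an isometry commuting with $L(0)$ and $L(\pm1)$. It preserves
$(w,Y(u,z)v)$ when each of $u,v,w$ is quasi-primary or the vacuum. For
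quasi-primary $u$ of weight $h$ we have
\begin{align*}
[L(-1),Y(u,z)]&=\partial_zY(u,z),\\
[L(1),Y(u,z)]&=(z^2\partial_z+2hz)Y(u,z).
\end{align*}
Together with $Y(L(-1)u,z)=\partial_zY(u,z)$, which holds for every $u$, these
relations extend the equality to all $u,v,w$. So $f$ is an isomorphism of vertex
algebras.

Finally, $x=f(\omega)-\omega'$ is quasi-primary of weight $2$, and $x(1)=0$
because $f$ preserves the grading. Skew-symmetry gives $0=x(1)\omega'=2x$. Hence
$f(\omega)=\omega'$. $\qed$

\medskip
We can now prove our main result.

\begin{theorem}\label{Main}
Let $V,V'$ be unitary VOAs with the same three-sheeted $n$-point functions. Then
the commutants $V^\ab$ and $(V')^\ab$ of their non-abelian currents are
isomorphic. If $V_1$ is abelian, then $V\cong V'$.
\end{theorem}

\textbf{Proof.} By Lemma \ref{LemCommutant} and Corollary \ref{CorAllGenera}, the
closed diagrams of $V^\ab$ and $(V')^\ab$ agree. Proposition \ref{PropInvariant}
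gives the first assertion.

If $V_1$ is abelian then $(V')^\ab\cong V$. By (\ref{candl}), $(V')^\ab$ then has
the same central charge as $V'$. So the vector $\omega^\sem$ of $V'$ has norm
zero and vanishes. Thus $V'=(V')^\ab$. $\qed$

\begin{remark}\label{RemFull}
{\rm By (\ref{Casimirs}) and Lemma \ref{LemCollide}, every closed diagram is also
a limit of combinations of derivatives of coefficients of the $Z_V^{(g)}$. So
Proposition \ref{PropInvariant} shows that the whole collection of partition
functions determines any unitary VOA, with no condition on $V_1$.}
\end{remark}

We conclude this section by identifying $\W$ for a single VOA without currents.

\begin{theorem}\label{SchurWeyl}
Let $V$ be unitary with $V_1=0$. Then the vectors $\Xi_h^{ij}$ generate the
fixed-point algebra $(V\otimes V\otimes V)^{\mathrm{Aut}(V)}$.
\end{theorem}

\textbf{Proof.} Take $r=1$. Automorphisms preserve $\omega$ and $(\,,)$, so they
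fix $\W$ pointwise. Conversely, $\W=\W^+$ by (\ref{threesheets}). So $\W$ is
stable under each $L_i(-1)$ and contains every $T_\Gamma$. It suffices to show
that an $\mathrm{Aut}(V)$-invariant vector
$w\in E=Q_{h_1}\otimes Q_{h_2}\otimes Q_{h_3}$ lies in the span $E'$ of the
vectors $T_\Gamma$ belonging to $E$.

Let $S_N\subseteq G$ be the stabilizer of $C_N$, and let $S=\bigcap_N S_N$. By the
proof of Proposition \ref{PropInvariant}, $S$ acts by automorphisms of $V$, so it
fixes $w$. Every neighborhood of $S$ contains $S_N$ for large $N$. Hence the
average $w_N$ of $w$ over $S_N$ tends to $w$.

For $N\geq\max h_i$, the map $gC_N\mapsto gw_N$ is well defined, continuous and
equivariant on the compact orbit $G_NC_N$. Approximate it uniformly by polynomial
maps, and average these over $G_N$. We obtain equivariant polynomial maps whose
values at $C_N$ tend to $w_N$. These values lie in $E'$. Since $E'$ is
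finite-dimensional, it contains each such $w_N$, and therefore $w$. $\qed$

\medskip
For example, pairs of branch points generate every Monster-invariant state in
$V^\natural\otimes V^\natural\otimes V^\natural$.

\section{Partition Functions on Trigonal Curves}

In this section $V$ is \emph{holomorphic}. That is, it is rational and
$C_2$-cofinite, and it is its own only irreducible module. We use the following
standard form of the sewing theorem \cite{H}, \cite{TUY}, \cite{G}, \cite{C2},
\cite{CC}.

\begin{description}
\item[(S)] For $g\geq2$ the partition function of $V$ is a holomorphic section
$Z_V^{(g)}$ of $\lambda^{c/2}$ over the moduli space of stable curves, where
$\lambda$ is the Hodge line bundle. Suppose that a family of genus $g$ curves is
sewn from spheres by relations $z_kz_k'=\epsilon_k$, with local coordinates
depending holomorphically on the parameters. Insert $\Omega(\epsilon_k)$ at the
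$k$th pair of points in the product of the genus zero correlation functions. The
resulting series converges for small $\epsilon_k$. It equals $Z_V^{(g)}$ in a
local frame of $\lambda^{c/2}$ that depends only on $c$ and on the family.
\end{description}

The frame is independent of $V$ because sewing gives projectively flat sections
of the line bundle of conformal blocks, and the scalar part of the connection
involves $V$ only through $c$. The series (\ref{Zg}) is the case of a single
sphere.

The map $x=z+\epsilon/z$ presents an annulus as a double cover of a disc,
branched at $x=\pm2\sqrt\epsilon$. Near the two boundary circles we have the
coordinates $z$ and $z'=\epsilon/z$. On either circle the change of
parametrization from this coordinate to $x$ is implemented by $U_\epsilon$, up to
a non-zero scalar depending only on $c$ and the sewing data \cite{H}.

Take three spheres and points $x_1,\ldots,x_n$. For each $k$, replace the discs
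about $x_k$ on sheets $i_k$ and $j_k$ by such an annulus with parameter
$\epsilon_k$. Suppose that all three pairs of sheets occur. The result is a
connected triple cover $X$ of the sphere with $2n$ simple branch points, so it
has genus $g=n-2$. By (\ref{Xi}) and (S),
\begin{equation}
Z_V^{(g)}(X)=\Phi\sum_{h_1,\ldots,h_n\geq0}\epsilon_1^{h_1}\cdots\epsilon_n^{h_n}
\big\langle Y(\Xi^{i_1j_1}_{h_1},x_1)\cdots Y(\Xi^{i_nj_n}_{h_n},x_n)\big\rangle,
\label{trigonal}
\end{equation}
where the nowhere vanishing factor $\Phi$ depends on $V$ only through $c$.

Since $\Xi_0$ is the vacuum, setting some $h_k=0$ deletes those insertions. Hence
any finite set of three-sheeted $n$-point functions occurs among the
coefficients of (\ref{trigonal}), for a suitable choice of the pairs $i_kj_k$, in
every sufficiently large genus.

\begin{theorem}\label{ThmTrigonal}
Consider unitary holomorphic VOAs of a fixed central charge.
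\begin{description}
\item[(i)] If $Z_V^{(g)}$ and $Z_{V'}^{(g)}$ agree on trigonal curves for
infinitely many $g$, then $V^\ab\cong(V')^\ab$. If also $V_1$ is abelian, then
$V\cong V'$.
\item[(ii)] Let $V^{(1)},\ldots,V^{(r)}$ be pairwise non-isomorphic, with abelian
weight one spaces. Then for all sufficiently large $g$ their partition functions
are linearly independent on the trigonal locus of genus $g$.
\end{description}
\end{theorem}

\textbf{Proof.} (i) By (\ref{trigonal}), $V$ and $V'$ have the same three-sheeted
$n$-point functions. Now apply Theorem \ref{Main}.

(ii) By Theorem \ref{Main}, the unital subalgebra $\W_0$ of $\C^r$ separates any
two coordinates. Hence $\W_0=\C^r$. So there are finitely many tuples of functions
(\ref{npoint}) whose values span $\C^r$. For large $g$ they all occur as
coefficients in (\ref{trigonal}). The coefficient vector of any linear relation
on the trigonal locus therefore annihilates $\C^r$, and is zero. $\qed$

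\medskip
Finally we show that two sheets are not enough. For an even unimodular lattice
$L$, the section $Z^{(g)}_{V_L}$ is the restriction to Jacobians of the Siegel
theta series $\Theta_L^{(g)}$ \cite{C2}. We quote the following result.

\begin{lemma}[Codogni \cite{C1}]\label{LemCodogni}
Let $L,L'$ be positive-definite even unimodular lattices of the same rank $l$ and
the same minimal norm $\mu$, with $l\leq8\mu$. Then $\Theta_L^{(g)}=\Theta_{L'}^{(g)}$
on hyperelliptic Jacobians of every genus. $\qed$
\end{lemma}

\begin{proposition}\label{PropSharp}
There are at least $10^7$ pairwise non-isomorphic unitary holomorphic VOAs of
central charge $32$, with abelian weight one spaces, that have the same
two-sheeted $n$-point functions and the same partition functions on all
hyperelliptic curves.
\end{proposition}

\textbf{Proof.} By \cite{K} there are at least $10^7$ isometry classes of even
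unimodular lattices $L$ of rank $32$ and minimal norm $4$. For each of them
$(V_L)_1$ is abelian, because $L$ has no roots. The lattice is recovered from
$V_L$ as the set of weights of $(V_L)_1$, so the VOAs are pairwise
non-isomorphic. Their hyperelliptic partition functions agree by Lemma
\ref{LemCodogni}. The construction leading to (\ref{trigonal}), carried out with
two spheres, produces hyperelliptic curves and has the two-sheeted functions as
its coefficients. These therefore agree as well. $\qed$

\medskip
By Theorem \ref{ThmTrigonal}, the partition functions of the same VOAs are
linearly independent on trigonal curves of large genus.

\end{document}
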